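\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\disc}{\operatorname{disc}}
\newcommand\idist[1]{\langle#1\rangle}

\title{Wirsing's conjecture fails in exact degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the exact degree form of Wirsing's conjecture. For every even $n\ge 6$ there are $\delta>0$ and a set of real numbers $\xi$, of positive Hausdorff dimension, for which $|\xi-\beta|\le H(\beta)^{-n-1+\delta}$ has only finitely many solutions in algebraic numbers $\beta$ of degree $n$. Every such number gives a divergent orbit in the space of lattices. We build these orbits from chains of quadratic polynomials with close roots, which we join by an equidistribution argument modulo powers of their resultants.
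\end{abstract}

\maketitle

\section{Introduction}

\subsection{Approximation in exact degree}
This article is about how well a real number can be approximated by algebraic numbers of a prescribed degree. For an algebraic number $\beta$, let $H(\beta)$ be the largest absolute value of a coefficient of its minimal polynomial over $\Z$.

\begin{defn}[Exponents of approximation]
Given $\xi\in\R$ and $n\ge1$, let $w_n^*(\xi)$ be the supremum of the numbers $w$ for which
\begin{equation*}
0<|\xi-\beta|\le H(\beta)^{-w-1}
\end{equation*}
has infinitely many solutions in algebraic numbers $\beta$ of degree at most $n$. Let $w^*_{=n}(\xi)$ be defined in the same way, with $\beta$ of degree exactly $n$.
\end{defn}

Both exponents are equal to $n$ for almost every $\xi$. Wirsing's conjecture \cite{Wi} asserts that $w_n^*(\xi)\ge n$ for every transcendental $\xi$. Its exact degree form is the following problem of Bugeaud \cite[\S10.2, Problem 23]{Bu}; see also \cite{Sc1,Sc2}.

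\begin{ques}\label{ques}
Is $w^*_{=n}(\xi)\ge n$ for every $n\geq 1$ and every transcendental $\xi\in\R$?
\end{ques}

For $n=1$ both statements follow from Dirichlet's theorem. For $n=2$ Wirsing's conjecture was proved by Davenport and Schmidt \cite{DS1}, and Question \ref{ques} was answered positively by Schleischitz \cite{Sc1}. For larger $n$ the literature contains lower bounds. Those for $w_n^*$ include $(n+1)/2$ in \cite{Wi}, $n/\sqrt3$ in \cite{BS} and $n/(2-\log2)$ in \cite{Po}. For $w^*_{=n}$, Bugeaud and Teuli\'e \cite{BT} obtained a bound of order $n/2$, which Schleischitz \cite{Sc2} improved for $n\le7$.

\subsection{Results in even degree}
Our main result answers Question \ref{ques} in the negative.

\begin{thm}\label{main-thm}
Let $n\ge6$ be even. There are $\delta>0$ and a set $\Xi\subset\R$ of transcendental numbers, of positive Hausdorff dimension, with the following property. For every $\xi\in\Xi$, all but finitely many of the algebraic numbers $\beta\in\mathbb C$ satisfying
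\begin{equation}\label{eq: main}
\deg\beta\le n\quad\text{and}\quad|\xi-\beta|\le H(\beta)^{-n-1+\delta}
\end{equation}
are quadratic. In particular,
\begin{equation*}
w^*_{=n}(\xi)\le n-\delta .
\end{equation*}
\end{thm}

\begin{rem}
The numbers in $\Xi$ have excellent quadratic approximations, so they do satisfy Wirsing's original conjecture, which we do not settle. Theorem \ref{main-thm} shows that a proof of that conjecture will sometimes have to produce approximations of lower degree. We also leave Question \ref{ques} open for $n=4$ and for odd $n\geq 3$. The value of $\delta$ given by the proof is very small.
\end{rem}

The closest earlier counterexample is Roy's \cite{Ro}, for approximation by cubic algebraic integers. There the obstruction comes from prescribing the leading coefficient. In our problem no coefficient is prescribed, and the obstruction is that a polynomial which is small at $\xi$ need not have a root correspondingly close to $\xi$ if its derivative is small too. This is the classical difficulty in Wirsing's problem. Davenport and Schmidt \cite{DS2} studied it for arbitrary pairs of linear forms, and polynomials with close roots are the standard means of separating Mahler's exponents from Koksma's (see \cite{Bu}).

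Here is the plan of the proof. Write $n=2j$. The number $\xi$ is a limit of roots of quadratic polynomials of rapidly growing height. Let $P$ and $Q$ be two consecutive ones. Liouville's inequality excludes unwanted solutions of \eqref{eq: main} at all heights except those near the height of some member of the chain, say $Q$. There we arrange that the polynomials which are small at $\xi$ are combinations of $P^j$, of multiples of $Q$, and of at most one more polynomial $U$. All of these will have a small derivative at $\xi$. The polynomial $U$ is needed when $P^j$ stops being small too early, and finding it is the main step (Propositions \ref{prop: dense} and \ref{prop: successor}).

\subsection{Divergent lattices}
This subsection only provides context, and the proofs do not depend on it. Following \cite{LRSY}, for the row $A=(\xi,\xi^2,\dots,\xi^n)$ we put
\begin{equation*}
x_A:=\begin{pmatrix}1&A\\0&I_n\end{pmatrix}\Z^{n+1},\qquad a_t:=\operatorname{diag}(e^t,e^{-t/n},\dots,e^{-t/n}).
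\end{equation*}
The bounded vectors of $a_tx_A$ correspond to integer polynomials $R$ of degree at most $n$ and height $O(X)$ with $R(\xi)=O(X^{-n})$, where $X=e^{t/n}$. Lachman, Rao, Shapira and Yifrach \cite{LRSY} sort lattices into $k$-divergent classes, $0\le k\le\infty$. The $0$-divergent lattices are those whose orbit eventually leaves every compact set.

If $\xi$ is transcendental and $x_A$ is $k$-divergent with $k\ge1$, then $w^*_{=n}(\xi)\ge n$, by the argument of \cite{DS3,BT}. Indeed, whenever $a_tx_A$ lies in a fixed compact set, one can find $R$ as above with $|R'(\xi)|\asymp X$ and $R\equiv x^n+2 \pmod 4$. This polynomial is irreducible of degree $n$ and has a root within $O(X^{-n-1})$ of $\xi$.

A counterexample must therefore be $0$-divergent. The existence results of \cite{LRSY} rest on the templates of \cite{DFSU}, which produce lattices with prescribed successive minima but do not place them on a given curve. For divergent orbits on plane polynomial curves see \cite{Ro} and the recent work of Moshchevitin \cite{Mo}. Theorem \ref{main-thm} requires more than divergence on a curve, since the directions of all the short vectors have to be controlled at all times.

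\section{Lattices attached to a quadratic polynomial}

Fix $n=2j$ with $j\ge3$. Let $V_d$ be the group of integer polynomials of degree at most $d$. We write $\|R\|$ for the largest absolute value of a coefficient of $R$, and $\idist{y}$ for the distance from $y$ to $\Z$. We freely use Gelfond's inequality $\|RS\|\asymp\|R\|\|S\|$ for polynomials of bounded degree.

Let $P\in V_2$ be primitive, with leading coefficient $a>0$ and distinct roots $\alpha,\alpha^*$. For $d\geq 2$ and $R,S\in V_d$ we put
\begin{equation}\label{eq: bracket}
[R,S]_P:=a^{d-1}\,\frac{R(\alpha)S(\alpha^*)-R(\alpha^*)S(\alpha)}{\alpha-\alpha^*}.
\end{equation}
The value of $d$ is $n$ unless we say otherwise.

\begin{lem}\label{lem: bracket}
The group $V_d/PV_{d-2}$ is free of rank $2$, and \eqref{eq: bracket} is an integer valued alternating form on it. Two elements form a basis if and only if their bracket is $\pm1$.
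\end{lem}

\begin{proof}
The quotient is torsion free by Gauss's lemma. The fraction in \eqref{eq: bracket} is a symmetric integer polynomial of degree at most $d-1$ in each of $\alpha,\alpha^*$. Hence the bracket is an integer polynomial in the coefficients of $P$, $R$ and $S$. It vanishes on multiples of $P$. Finally, the image of $V_1$ has index $a^{d-1}$ in the quotient, and $[x,1]_P=a^{d-1}$.
\end{proof}

The construction depends on two constants $\eps$ and $C$, which are specified below.

\begin{defn}[Admissible polynomials]
An admissible polynomial is a primitive irreducible quadratic $P\in V_2$ with leading coefficient $a>0$, together with an ordering $\alpha,\alpha^*$ of its roots, such that the roots are real and
\begin{equation*}
|\alpha|\le1-\frac1a,\qquad a^{-\eps/2}\le|\alpha-\alpha^*|\le1 .
\end{equation*}
For such a polynomial we write
\begin{equation*}
\rho:=|\alpha-\alpha^*|,\qquad D:=a\rho=\sqrt{\disc P},\qquad T:=a^{\eps}.
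\end{equation*}
\end{defn}

Note that $\|P\|\asymp a$. In expressions such as $T^{O(1)}$ and $a^{O(1)}$, the exponent is bounded in terms of $n$ alone. We first take $\eps>0$ so small that each of the finitely many quantities $T^{O(1)}$ below is at most $a^{1/100}$. We then take $C\ge10/\eps$ so large that each quantity $a^{O(1)}$ is at most $a^{C/(100n)}$. Thus $\eps$, $C$ and all implied constants depend only on $n$. We always assume that $a$ is sufficiently large, and the symbols $o(\cdot)$ and $\sim$ refer to $a\to\infty$.

From now until \S\ref{sec: dimension}, $P$ is a fixed admissible polynomial. For $S\in V_2$ let
\begin{equation*}
N(S):=a^2S(\alpha)S(\alpha^*)\in\Z .
\end{equation*}
This is the resultant of $P$ and $S$ as binary quadratic forms. So a prime divides $N(S)$ exactly when the reductions of these forms have a common factor. For $0\le i\le8$ we put $t_i:=a^{C+i/100}$ and
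\begin{equation*}
v_i(S):=\sqrt{a/\rho}\,\big(t_iS(\alpha),\ t_i^{-1}S(\alpha^*)\big),\qquad\Gamma_i:=v_i(V_2).
\end{equation*}
By Lemma \ref{lem: bracket} with $d=2$, each $\Gamma_i\cong V_2/\Z P$ is a unimodular lattice in $\R^2$. If $v_i(S)=(s_1,s_2)$, then
\begin{equation}\label{eq: norm}
N(S)=Ds_1s_2 .
\end{equation}
If $v_i(S)$ is primitive, then $P$ and $S$ are linearly independent modulo every prime. In particular $S+mP$ is then primitive for all $m\in\Z$.

\begin{defn}[Cuspidal polynomials]
We call $P$ cuspidal if one of $\Gamma_0,\dots,\Gamma_8$ contains a nonzero vector of supremum norm at most $1/T$.
\end{defn}

\begin{lem}\label{lem: sieve}
If $P$ is not cuspidal, then for each $i$ there is $S_i\in V_2$ such that $v_i(S_i)$ is primitive and lies in $[T^3,2T^3]^2$, and $N(S_i)$ is coprime to $aD^2$.
\end{lem}

\begin{proof}
Let $p$ be a prime dividing $aD^2$. The quadratic form $N$ on $\Gamma_i$ is nonzero modulo $p$, because some linear form over $\mathbb F_p$ does not divide $P$ and we may evaluate $N$ at its square. Its zeros modulo $p$ are therefore covered by two distinct sublattices of index $p$. We count the points in the square which avoid these sublattices, and which avoid $p\Gamma_i$ for all other primes $p$.

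A sublattice of $g\Gamma_i$ of index $I$ in $\Gamma_i$ has $T^6/I+O(1+T^4/g)$ points in the square, and none if $g>2T^4$. By inclusion and exclusion our count is
\begin{equation*}
T^6\prod_{p\mid aD^2}\Big(1-\frac1p\Big)^2\sum_{\substack{g\le2T^4\\ \gcd(g,aD^2)=1}}\frac{\mu(g)}{g^2}+O\big(T^4a^{o(1)}\big).
\end{equation*}
The sum exceeds $1/3$ and the product is $a^{-o(1)}$, so the count is positive.
\end{proof}

\section{Equidistribution modulo the resultant}

In this section $P$ is not cuspidal, and $S_0,\dots,S_8$ are given by Lemma \ref{lem: sieve}. By \eqref{eq: norm} we have $N(S_i)\asymp DT^6$ and $N(S_i)\ge a$. Put
\begin{equation*}
\tau:=T^{-7j(n+2)},\qquad L:=\lceil\tau^{-n^2}\rceil=T^{O(1)},
\end{equation*}
and for $r\in\Z$ put
\begin{equation*}
B_r(x):=\frac{P(x)^j-P(r)^j}{x-r}\in V_{n-1}.
\end{equation*}
The leading coefficient of $B_r$ is $a^j$. Our goal is to prescribe its other coefficients approximately, modulo a power of the resultant.

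\begin{prop}\label{prop: dense}
There is $S\in\{S_0,\dots,S_8\}$ with the following property, where $N=N(S)$. For every real polynomial $B$ of degree $n-1$ with leading coefficient $a^j$, there are $r,m\in\Z$ and $A\in V_{n-2}$ such that
\begin{equation}\label{eq: dense}
N\mid P(r),\qquad N^j\mid S(r)+mP(r),\qquad\|B_r-N^jA-B\|\le\tau N^j .
\end{equation}
\end{prop}

To begin, let $S$ be any of the $S_i$, and let $N=N(S)$. Modulo a prime $p\mid N$, the polynomial $P$ has degree $2$ and distinct roots. Exactly one of them is a root of $S$, so both lie in $\mathbb F_p$. By Hensel's lemma $P$ splits over $\Z_p$. Hence there are integers $r_0,r_1$ with
\begin{equation*}
P\equiv a(x-r_0)(x-r_1)\pmod{N^{j}},\qquad N\mid S(r_0),\qquad\gcd(r_0-r_1,N)=1 .
\end{equation*}

Let $r=r_0+Nt$ with $\gcd(t,N)=1$. Then $N$ divides $S(r)$ and $P(r)$, and $P(r)/N$ is coprime to $N$. So the two divisibility conditions in \eqref{eq: dense} hold for a suitable $m$. Moreover,
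\begin{equation*}
(x-r)B_r\equiv a^j(x-r_1)^j\big((x-r_0)^j-(Nt)^j\big)\pmod{N^j}.
\end{equation*}
We divide by the monic polynomial $x-r=(x-r_0)-Nt$ and subtract the same formula with $t=0$. This gives, in the torus $\R[x]_{\le n-2}/V_{n-2}$,
\begin{equation}\label{eq: orbit}
\frac{B_r-B_{r_0}}{N^j}=z(t):=a^j\sum_{s=1}^{j-1}\frac{t^s}{N^{j-s}}\,W_s,\qquad W_s:=(x-r_0)^{j-1-s}(x-r_1)^j .
\end{equation}

\begin{defn}[Resonance]
We call $S$ resonant if there are an integer $1\le q\le L$ and a nonzero linear map $h:V_{n-2}\to\Z$, with $|h(x^l)|\le L$ for all $l$, such that
\begin{equation}\label{eq: resonance}
N^{j-s}\mid q\,h(W_s)\qquad\text{for }1\le s\le j-1 .
\end{equation}
\end{defn}

\begin{lem}\label{lem: weyl}
If $S$ is not resonant, then it has the property stated in Proposition \ref{prop: dense}.
\end{lem}

\begin{proof}
It suffices to show that the points $z(t)$ with $\gcd(t,N)=1$ meet every cube of side $\tau$. We use Hua's estimate \cite[Theorem 7.1]{Va} in the following form. If $f\in\Q[t]$ has degree less than $j$ and no constant term, and $q$ is the least common denominator of its coefficients, then the mean of $e^{2\pi if(t)}$ over a period is $O(q^{-1/j})$.

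Let $h\neq0$ satisfy $|h(x^l)|\le L$ for all $l$, and let $f(t)=h(z(t))$. Since $a$ is coprime to $N$ and $S$ is not resonant, $f$ has denominator greater than $L$. For $g\mid N$ the polynomial $f(gt)$ has denominator at least $L/g^{j-1}$. By M\"obius inversion, the mean of $e^{2\pi if(t)}$ over the residues $t$ modulo $N^j$ which are coprime to $N$ is
\begin{equation*}
\ll\frac N{\varphi(N)}\sum_{g\mid N}\frac1g\Big(\frac L{g^{j-1}}\Big)^{-1/j}\le L^{-1/j}a^{o(1)}.
\end{equation*}
The Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT} bounds the discrepancy of our points by $O(1/L)$ plus $O((\log L)^{n-1})$ times the largest of these means. So the discrepancy is at most $\tau^{2n}a^{o(1)}$. This is less than the volume $\tau^{n-1}$ of the cube.
\end{proof}

We next show that a resonance forces $r_1$ to be a root of a small polynomial to a large modulus. This is where we need $j\ge3$.

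\begin{lem}\label{lem: structure}
If $S$ is resonant, then there is a primitive squarefree $G\in\Z[x]$ of degree $e\in\{1,2\}$ with $\|G\|\le T^{O(1)}$ and
\begin{equation*}
M:=\gcd\big(G(r_1),N^e\big)\ge a^{e-1/3}\,T^{-O(1)}.
\end{equation*}
\end{lem}

\begin{proof}
For $0\le l\le j-2$ define $\phi_l(y):=h\big((x-y)^{j+l}\big)\in\Z[y]$. The polynomial $\phi:=\phi_{j-2}$ is nonzero and has degree at most $2j-2$. Each $\phi_l$ is a nonzero constant times the derivative $\phi^{(j-2-l)}$.

Let $G$ be the primitive squarefree polynomial whose roots are the roots of $\phi$ of multiplicity at least $j-1$, and let $e=\deg G$. Then $e\le2$. The greatest common divisor of the $\phi_l$ in $\Q[y]$ is $G^\nu$, where $1\le\nu\le j$, and $\nu=1$ if $e=2$. Furthermore,
\begin{equation*}
\phi_l=G^{\nu+l}\psi_l,\qquad\text{with }\psi_l\in\Z[y]\text{ and }\psi_0\text{ coprime to }G .
\end{equation*}
All these polynomials have height at most $T^{O(1)}$. By Cramer's rule there is an integer $1\le c\le T^{O(1)}$ such that, in the ring $\Z[y]$,
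\begin{equation*}
cG^\nu\in(\phi_0,\dots,\phi_{j-2})\qquad\text{and}\qquad c\in(G,\psi_0).
\end{equation*}

Put $g=G(r_1)$. The $W_s$ form a basis of $(x-r_1)^jV_{j-2}$, so \eqref{eq: resonance} gives $N\mid q\phi_l(r_1)$ for every $l$. Hence
\begin{equation}\label{eq: div1}
N\mid qc\,g^\nu .
\end{equation}
Expanding $W_1$ in powers of $x-r_1$, we also have
\begin{equation*}
h(W_1)=\sum_{l=0}^{j-2}\binom{j-2}l(r_1-r_0)^{j-2-l}\phi_l(r_1)=g^\nu\zeta,
\end{equation*}
where $\zeta\equiv(r_1-r_0)^{j-2}\psi_0(r_1)\pmod g$. Thus
\begin{equation}\label{eq: div2}
N^{j-1}\mid q\,g^\nu\zeta .
\end{equation}

Let $v$ be the valuation at a prime dividing $N$. If $v(g)\le v(c)$, then \eqref{eq: div1} gives $v(N)\le(j+1)v(qc)$. If $v(g)>v(c)$, then $v(\psi_0(r_1))\le v(c)$, so $v(\zeta)\le v(c)$ and we apply \eqref{eq: div2}. In both cases
\begin{equation*}
\nu\,v(g)\ge(j-1)v(N)-j^2v(qc).
\end{equation*}
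If $e=0$, this gives $N\le T^{O(1)}$, which is false. If $e=1$, it gives $M\ge N^{(j-1)/j}T^{-O(1)}$. If $e=2$, it gives $M\ge N^2T^{-O(1)}$. Since $j\ge3$ and $N\ge a$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: dense}]
By Lemma \ref{lem: weyl} it is enough to find one $S_i$ which is not resonant. Suppose that all nine are resonant, and let $G_i,e_i,M_i$ be given by Lemma \ref{lem: structure}. Since $G_i$ has small height, it vanishes at neither $\alpha$ nor $\alpha^*$.

Two non-proportional irreducible factors $F_1,F_2$ of $G_0\cdots G_8$ have a nonzero resultant, and so $\max(|F_1(\alpha)|,|F_2(\alpha)|)\ge T^{-O(1)}$. Thus all irreducible factors, with at most one exception $F_\alpha$, have absolute value between $T^{-O(1)}$ and $T^{O(1)}$ at $\alpha$. The same holds at $\alpha^*$, with at most one exception $F_{\alpha^*}$. We sort the nine indices into eight classes according to the value of $e_i$ and to whether $F_\alpha$ and $F_{\alpha^*}$ divide $G_i$. Two indices $i<k$ lie in the same class. For them $e_i=e_k=:e$, and
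\begin{equation}\label{eq: same type}
\left|\frac{G_k(\alpha)\,G_i(\alpha^*)}{G_k(\alpha^*)\,G_i(\alpha)}\right|\le T^{O(1)}.
\end{equation}

Consider the integer $I=[S_i^eG_i,S_k^eG_k]_P$, taken with $d=3e$. For a prime $p\mid M_iM_k$ we may compute $I$ from the roots of $P$ in $\Z_p$, whose difference is a unit. The values of $S_i^eG_i$ at both roots lie in $M_i\Z_p$, and likewise for $k$. So $I$ is divisible by
\begin{equation*}
M_iM_k\ge a^{2e-2/3}\,T^{-O(1)}.
\end{equation*}
Computing with the real roots, we find
\begin{equation*}
|I|\le a^{3e-1}\,a^{-e}\,(t_k/t_i)^e\,T^{O(1)}\le a^{2e-0.84}\,T^{O(1)}.
\end{equation*}
Hence $I=0$. This says that the left side of \eqref{eq: same type} is equal to
\begin{equation*}
\left|\frac{S_i(\alpha)\,S_k(\alpha^*)}{S_i(\alpha^*)\,S_k(\alpha)}\right|^e\asymp(t_k/t_i)^{2e}\ge a^{1/50},
\end{equation*}
which is a contradiction.
\end{proof}

\section{Existence of successors}

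We now pass from $P$ to the next polynomial in the chain. If $P$ is cuspidal, choose $i$ and $S$ such that $v_i(S)$ is primitive of norm at most $1/T$ and $S(\alpha^*)>0$. Otherwise let $S$ be given by Proposition \ref{prop: dense}. Put $N=N(S)\neq 0$ and
\begin{equation*}
\kappa:=\begin{cases}|N|T^{1/n}/D&\text{if $P$ is cuspidal},\\ 1/T&\text{otherwise},\end{cases}
\qquad\qquad E:=\Big(\frac{|N|}{D\kappa}\Big)^j .
\end{equation*}
By \eqref{eq: norm} we have $1/a\le\kappa\le1/T$, and
\begin{equation}\label{eq: E}
E=T^{-1/2}\ \text{ if $P$ is cuspidal},\qquad E\asymp T^{7j}\ \text{ otherwise}.
\end{equation}
We also need the number
\begin{equation*}
\vartheta:=\frac1{\lceil ET^{1/2}\rceil+\sqrt2}.
\end{equation*}
It satisfies $E\vartheta\asymp T^{-1/2}$, and $\vartheta>1/3$ if $P$ is cuspidal. For nonzero $q\in\Z$ we have
\begin{equation}\label{eq: theta}
\idist{q\vartheta}=|q|\vartheta\ \text{ if }|q|\vartheta\le\tfrac13,\qquad\idist{q\vartheta}\gg\frac1{|q|}\ \text{ if }|q|\vartheta>\tfrac13 .
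\end{equation}
Indeed, let $p$ be the integer nearest to $q\vartheta$. The claim is clear if $p=0$, and otherwise $|q\vartheta-p|\ge\vartheta\idist{p\sqrt2}\gg\vartheta/|p|\gg1/|q|$.

\begin{defn}[Successors]\label{def: successor}
An admissible polynomial $Q$, with leading coefficient $b$ and roots $\gamma,\gamma^*$, is a successor of $P$ if the following conditions hold.
\begin{enumerate}
\item[(a)] We have $a^{C-2}\le b\le a^C$ and
\begin{equation*}
|\gamma-\alpha|\le b^{-2},\qquad|\gamma-\gamma^*|\asymp\kappa,\qquad|P(\gamma)|^j\asymp Eb^{-n}.
\end{equation*}
\item[(b)] There is $U\in V_n$ with $[U,P^j]_Q=1$ such that $\theta:=U(\gamma)/P(\gamma)^j$ satisfies $|\theta-\vartheta|\le b^{-2/3}$.
\item[(c)] If $P$ is not cuspidal, then this $U$ also satisfies
\begin{equation*}
\|U\|\asymp bT/E,\qquad|U'(\gamma)|\ll bE^{-n-2}.
\end{equation*}
\end{enumerate}
The implied constants are those obtained in the next proof.
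\end{defn}

\begin{prop}\label{prop: successor}
The polynomial $P$ has at least $a$ distinct successors.
\end{prop}

\begin{proof}
We look for them among the primitive polynomials $Q=S+mP$, $m\in\Z$.

\smallskip
\noindent\emph{Step 1: the size of $m$.}
Put $Z=S(\alpha^*)/\rho^2$ and $\sigma=S(\alpha)=N/(D^2Z)$. By \eqref{eq: norm} the second coordinate of $v_i(S)$ lies between $1/a$ and $2T^3$. Hence $a^{C-3/2}\le Z\le a^{C-1/4}$, and $|\sigma|Z\le1$. Write
\begin{equation*}
Q=\sigma+y(x-\alpha)+b(x-\alpha)^2 .
\end{equation*}
As $m$ varies, $y=Q'(\alpha)$ runs over a progression of difference $D$. Evaluating at $\alpha^*$ gives
\begin{equation*}
b=Z-\frac{\sigma+y(\alpha^*-\alpha)}{\rho^2}.
\end{equation*}
Since $\kappa=o(\rho)$, there is a real value $y_0\sim\kappa Z$ of $y$ for which $y=\kappa b$. We only consider those $m$ for which
\begin{equation}\label{eq: range}
y_0\le y\le y_0+Z^{4/5}.
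\end{equation}
For them $b\sim Z$, $y/b=\kappa+O(Z^{-1/5})$ and $\sqrt{\disc Q}=y+O(1/y)$. So $Q$ has real roots $\gamma>\gamma^*$, with
\begin{equation}\label{eq: roots}
|\gamma-\alpha|\sim\frac{|\sigma|}y\sim\frac{E^{1/j}}{Db^2},\qquad\gamma^*=\alpha-\kappa+O(Z^{-1/5}).
\end{equation}
As $|P(\gamma)|\sim D|\gamma-\alpha|$, this proves (a). It also gives $|\gamma|\le1-1/b$ and $b^{-\eps/2}\le|\gamma-\gamma^*|\le1$. Thus $Q$ is admissible as soon as it is irreducible.

\smallskip
\noindent\emph{Step 2: the residue class of $m$.}
We choose a class modulo $2|N|^j$ such that, for every $m$ in it, some $U\in V_n$ has $[U,P^j]_Q=1$.

Suppose first that $P$ is cuspidal. By Lemma \ref{lem: bracket} we need $P^j$ to be primitive in $V_n/QV_{n-2}$. This holds if there is no prime $p$ modulo which the binary form $Q$ divides the binary form $P^j$. For $p\nmid N$ the two forms are coprime. For $p\mid N$ we have $P\equiv\ell\ell_1$ and $S\equiv\ell\ell_2$, with linear forms $\ell,\ell_1,\ell_2$ of which the last two are independent. The factor $\ell_2+m\ell_1$ of $Q$ is never proportional to $\ell_1$, and it is proportional to $\ell$ for at most one residue $m$ modulo $p$. We avoid that residue for each $p\mid N$.

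Suppose now that $P$ is not cuspidal. Let $\omega=\alpha-\kappa$, and define a real number $\lambda$ and a real polynomial $B$ by
\begin{equation}\label{eq: target}
P^j=(x-\omega)B+N^j\lambda\,(x-\alpha).
\end{equation}
Evaluation at $\omega$ gives $|\lambda|\asymp(D\kappa/N)^j/\kappa=T/E$. The polynomial $B$ has degree $n-1$ and leading coefficient $a^j$, and $\|B\|\ll N^j$. Let $r,m,A$ be as in \eqref{eq: dense}. These conditions persist when $m$ varies in its class modulo $2N^j$. Put $\ell=(Q-Q(r))/(x-r)$. The identity
\begin{equation*}
P^j\ell-QB_r=\frac{P(r)^j\,Q-Q(r)\,P^j}{x-r}
\end{equation*}
shows that
\begin{equation}\label{eq: U}
U:=\frac{P^j\ell-Q\,(B_r-N^jA)}{N^j}
\end{equation}
lies in $V_n$. Since $\ell(\gamma)-\ell(\gamma^*)=b(\gamma-\gamma^*)$ and $b^2P(\gamma)P(\gamma^*)=N$, we have $[U,P^j]_Q=1$.

\smallskip
\noindent\emph{Step 3: the value of $\theta$.}
For $R\in V_n$ put
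\begin{equation*}
\Lambda(R):=b^n\big(R(\gamma)P(\gamma^*)^j+R(\gamma^*)P(\gamma)^j\big).
\end{equation*}
Like the bracket, this is an integer polynomial in the coefficients of $R$ and $Q$. From $b^2P(\gamma)P(\gamma^*)=N$ and $[U,P^j]_Q=1$ we get
\begin{equation}\label{eq: theta formula}
\theta=\frac{\Lambda(U)+\sqrt{\disc Q}}{2N^j}.
\end{equation}
The congruence $\Lambda(R)\equiv\Lambda(U)\,[R,P^j]_Q\pmod{2N^j}$ holds for $R=U$, for $R=P^j$ and for $R\in QV_{n-2}$. By Lemma \ref{lem: bracket} it holds for all $R\in V_n$. Modulo $2N^j$, the linear forms $\Lambda$ and $[\,\cdot\,,P^j]_Q$ do not change as $m$ varies in its class. Therefore neither does the residue of $\Lambda(U)$.

Write the members of the class as $m_0+2N^jl$. By \eqref{eq: theta formula},
\begin{equation*}
\theta\equiv\theta_0\pm lD+O(1/y)\pmod1,
\end{equation*}
where $\theta_0$ and the sign do not depend on $l$. Since $D^2$ is an integer and not a square, $\idist{qD}\gg1/(qD)$ for all $q\ge1$. It follows from Dirichlet's theorem that any $J$ consecutive multiples of $D$ are $O(D/J)$-dense modulo $1$. An interval of values of $y$ of length $Z^{3/4}$ provides $J\ge Z^{3/4}a^{-O(1)}$ consecutive values of $l$. So each such interval inside \eqref{eq: range} gives an $m$ with $\idist{\theta-\vartheta}\le b^{-2/3}$. There are more than $a$ disjoint intervals of this kind.

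For each of these $m$ we add an integer multiple of $P^j$ to $U$ and obtain (b). By \eqref{eq: theta} we have $\idist{2N^j\vartheta}\ge a^{-O(1)}$, so $2N^j\theta$ is not an integer. By \eqref{eq: theta formula}, $\disc Q$ is not a square, and $Q$ is irreducible.

\smallskip
\noindent\emph{Step 4: the shape of $U$.}
Suppose that $P$ is not cuspidal. The last adjustment only changed the constant term of $\ell$ in \eqref{eq: U}, and now $\ell=b(x-\gamma)+N^j\theta$. Hence
\begin{equation*}
U=\theta P^j+b(x-\gamma)\,\frac{P^j-(x-\gamma^*)(B_r-N^jA)}{N^j}.
\end{equation*}
By \eqref{eq: dense}, \eqref{eq: roots} and \eqref{eq: target}, the fraction differs from $\lambda(x-\alpha)$ by a polynomial of height $O(\tau)$. Consequently
\begin{equation*}
\|U-b\lambda(x-\gamma)^2\|\ll b\tau .
\end{equation*}
Since $|\lambda|\asymp T/E$ and $\tau\asymp E^{-n-2}$, this proves (c).
\end{proof}

\section{Small derivatives and repulsion of roots}

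We show that, at heights near that of a successor, other polynomials have no root close to $\gamma$.

\begin{prop}\label{prop: repulsion}
Let $Q$ be a successor of $P$. Let $R\in V_n$ be divisible by neither $P$ nor $Q$, and suppose that $X=\|R\|$ satisfies
\begin{equation*}
b^{1-1/(2n)}\le X\le b^{5/4}.
\end{equation*}
Then every complex root $\beta$ of $R$ satisfies $|\beta-\gamma|>T^{1/4}X^{-n-1}$.
\end{prop}

\begin{proof}
Suppose that $|\beta-\gamma|\le T^{1/4}X^{-n-1}$. Put $Y=X/b$ and $u=b^n|R(\gamma)|$. Taylor's formula at $\gamma$ gives
\begin{equation}\label{eq: upper}
u\ll T^{1/4}\,Y^{-n-1}\,\frac{|R'(\gamma)|+1}b\ll T^{1/4}\,Y^{-n}.
\end{equation}
We also have $|R(\gamma^*)|\ll X\kappa$. By Lemma \ref{lem: bracket} we can write
\begin{equation*}
R=qU+pP^j+QA,\qquad p,q\in\Z,\quad A\in V_{n-2},
\end{equation*}
with $q=[R,P^j]_Q$. The definition of the bracket and Definition \ref{def: successor}(a) give
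\begin{equation*}
|q|\ll EY+a^{O(1)}b^{-1}Y^{-n}=EY+o(1).
\end{equation*}
As $q$ is an integer, we obtain the first of the estimates
\begin{equation}\label{eq: q and u}
|q|\ll EY,\qquad u\asymp E\,|q\theta+p| .
\end{equation}
The second follows by evaluating $R$ at $\gamma$. Together with \eqref{eq: upper} they show that $|p|\le a^{O(1)}b^{1/2}$, and so
\begin{equation}\label{eq: negligible}
\|pP^j\|\le b^{2/3}=o(X).
\end{equation}
We consider three possibilities.

\begin{enumerate}
\item[(i)] \emph{$|q|\vartheta>1/3$.} We have $q^2|\theta-\vartheta|\le a^{O(1)}b^{1/2-2/3}=o(1)$, so \eqref{eq: theta} gives $\idist{q\theta}\gg1/|q|$. By \eqref{eq: q and u}, $u\gg1/Y$, and then \eqref{eq: upper} gives $Y^{n-1}\ll T^{1/4}$. This is impossible, because
\begin{equation*}
Y\gg\frac{|q|}E\gg\frac1{E\vartheta}\gg T^{1/2}.
\end{equation*}

\item[(ii)] \emph{$q=0$.} Then $p\ne0$ and $A\ne0$ by the hypothesis on $R$. By \eqref{eq: negligible} we have $Y\asymp\|A\|\ge1$. Since $|Q'(\gamma)|\ll b/T$, we get $|R'(\gamma)|\ll bY/T$. Now \eqref{eq: upper} gives $u\ll T^{-3/4}$. This contradicts $u\gg E\ge T^{-1/2}$.

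\item[(iii)] \emph{$0<|q|\vartheta\le1/3$.} In this case $P$ is not cuspidal, so Definition \ref{def: successor}(c) applies. By \eqref{eq: theta} and \eqref{eq: q and u},
\begin{equation}\label{eq: lower}
u\gg E|q|\vartheta\gg|q|\,T^{-1/2}.
\end{equation}
The bounds for $U'(\gamma)$ and $Q'(\gamma)$, together with \eqref{eq: upper} and \eqref{eq: negligible}, give
\begin{equation*}
u\ll T^{1/4}\,Y^{-n-1}\Big(\frac{|q|}{E^{n+2}}+\frac{\|A\|}T\Big).
\end{equation*}
The bound for $\|U\|$ gives $\|A\|\ll\max(Y,|q|T/E)$. There are three subcases.

If $A=0$, then $Y\asymp|q|T/E\ge1/E$, and so $u\ll|q|T^{1/4}/E$.

If $A\ne0$ and $Y\ge|q|T/E$, then $1\le\|A\|\ll Y$, and so $u\ll|q|T^{-3/4}$.

If $A\ne0$ and $Y<|q|T/E$, then $1\le\|A\|\ll|q|T/E\ll TY$ by \eqref{eq: q and u}, and so $u\ll|q|T^{n+5/4}/E$.

Since $E\gg T^{n+2}$ by \eqref{eq: E}, each subcase gives $u\ll|q|T^{-3/4}$. This contradicts \eqref{eq: lower}.\qedhere
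\end{enumerate}
\end{proof}

\section{The limit set and a lower bound on dimension}\label{sec: dimension}

For a large integer $a_0$, the polynomial $P_0=a_0x^2-a_0x+1$ is admissible, with $\alpha$ its smaller root. Starting from $P_0$, we use Proposition \ref{prop: successor} to build a tree in which a polynomial with leading coefficient $a$ has exactly $a$ distinct successors as children. Along a branch $(P_k)_{k\ge0}$, with leading coefficients $a_k$ and distinguished roots $\alpha_k$, we have $|\alpha_{k+1}-\alpha_k|\le a_{k+1}^{-2}$. Hence the roots converge to a number $\xi$ with
\begin{equation}\label{eq: limit}
|\xi-\alpha_k|\le2a_{k+1}^{-2}\le2a_k^{-2(C-2)}.
\end{equation}
Let $\Xi_0$ be the set of these limits.

\begin{lem}\label{lem: dimension}
The Hausdorff dimension of $\Xi_0$ is at least $1/(5C^2)$.
\end{lem}

\begin{proof}
Choose a branch at random, taking each child with equal probability, and let $\mu$ be the distribution of $\xi$. A vertex other than the root, with leading coefficient $a$, is visited with probability at most $a^{-1/C}$.

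Two distinct children of a vertex with leading coefficient $a$ have a nonzero resultant, so their roots are at distance $\gg a^{-4C}$. By \eqref{eq: limit}, two branches which separate at this vertex have limits at distance at least $a^{-5C}$. In particular $\mu$ has no atoms.

Let $I$ be an interval of length less than $a_0^{-5C}$ which contains at least two points of $\Xi_0$. Let $a$ be the leading coefficient of the last vertex common to all branches with limit in $I$. Then $|I|\ge a^{-5C}$, so this vertex is not the root, and
\begin{equation*}
\mu(I)\le a^{-1/C}\le|I|^{1/(5C^2)}.
\end{equation*}
The mass distribution principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm}]
Let $\delta=\eps/(10C)$, and let $\Xi$ be the set of transcendental numbers in $\Xi_0$. It has positive dimension by Lemma \ref{lem: dimension}. Let $\xi\in\Xi$ be the limit of the branch $(P_k)$. Suppose that $\beta$ satisfies \eqref{eq: main}, is not quadratic, and has large height $X$. Its minimal polynomial $R\in V_n$ is divisible by none of the $P_k$. Choose $k$ such that $a^{5/4}\le X\le b^{5/4}$, where $a=a_k$ and $b=a_{k+1}$.

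Assume first that $X\le b^{1-1/(2n)}$. The number $a^nR(\alpha_k)R(\alpha_k^*)$ is a nonzero integer, and so
\begin{equation*}
1\ll a^nX^2|\alpha_k-\beta|\ll a^nX^2b^{-2}+a^nX^{1-n+\delta}\le a^nb^{-1/n}+a^{(5+5\delta-n)/4}.
\end{equation*}
Since $n\ge6$, the right side tends to $0$ as $k\to\infty$. This is a contradiction.

Assume now that $X\ge b^{1-1/(2n)}$. Then $X^\delta\le a^{\eps/8}$, and \eqref{eq: limit} gives $|\xi-\alpha_{k+1}|\le X^{-n-1}$. Therefore
\begin{equation*}
|\beta-\alpha_{k+1}|\le a^{\eps/4}X^{-n-1},
\end{equation*}
which contradicts Proposition \ref{prop: repulsion} for $P=P_k$ and $Q=P_{k+1}$.

So the non-quadratic solutions of \eqref{eq: main} have bounded height, and there are only finitely many of them.
\end{proof}

\end{document}
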